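\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide,url}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ep}{\varepsilon}
\newcommand{\free}[1]{\mathcal{F}({#1})}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}
\newcommand{\n}[1]{\|{#1}\|}
\newcommand{\tn}[1]{|\kern-.9pt|\kern-.9pt|{#1}|\kern-.9pt|\kern-.9pt|}
\newcommand{\ip}[2]{\langle{#1},{#2}\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\aspan}{span}

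\begin{document}
\title[A dichotomy for Lipschitz-free spaces]{A universality dichotomy for Lipschitz-free spaces over convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a convex subset of a Banach space. We show that the Lipschitz-free space $\free{M}$ either has no subspace isomorphic to $c_0$, or contains a copy of every separable Banach space. We determine which alternative holds, both in terms of the metric of $M$ and in terms of operators from $L_1$ into its closed span. In particular, we characterize the Banach spaces whose free space is universal, a problem that originates in a question of Dutrieux and Ferenczi. The dividing line lies strictly between the Radon--Nikod\'ym property and strong regularity.
\end{abstract}

\subjclass[2020]{Primary 46B03, 46B22, 46B80}
\maketitle

\section{Introduction and main results}\label{s:intro}

Let $M$ be a metric space with a base point $0$. The real Lipschitz functions on $M$ that vanish at $0$, normed by the Lipschitz constant, form a Banach space $\Lip_0(M)$. The evaluations $\delta(x)$, $x\in M$, generate a closed subspace $\free{M}$ of $\Lip_0(M)^*$, called the \emph{Lipschitz-free space} over $M$. Its dual is $\Lip_0(M)$, and every Lipschitz map from $M$ into a Banach space that vanishes at $0$ extends to a bounded operator on $\free{M}$. A bi-Lipschitz embedding of one metric space into another induces an isomorphic embedding of the free spaces. For these facts see \cite{gk,cdw}. If $f$ is any Lipschitz function and $\mu\in\free{M}$, then $\ip{f}{\mu}$ means $\ip{f-f(0)}{\mu}$. A compactly supported probability measure $\nu$ on $M$ is identified with $\int\delta\dd\nu\in\free{M}$, so the distance between two such measures is their Wasserstein distance. All Banach spaces are real.

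Call a Banach space \emph{universal} if it contains an isomorphic copy of every separable Banach space. Godefroy and Kalton proved that each separable Banach space $X$ embeds linearly into $\free{X}$ \cite[Theorem 3.1]{gk}. Together with Aharoni's theorem \cite{a}, this shows that $\free{M}$ is universal whenever $M$ contains a bi-Lipschitz copy of $c_0$. Dutrieux and Ferenczi asked about the converse \cite{df}. It fails for bounded sets. Indeed, Godefroy and Ozawa showed that a separable Banach space $X$ embeds linearly into $\free{K}$ for every closed convex set $K\ni0$ whose span is dense in $X$ \cite[Theorem 4]{go}, and H\'ajek, Lancien and Perneck\'a found universal free spaces over Cantor sets \cite{hlp}. C\'uth, Doucha and Wojtaszczyk then raised the problem for Banach spaces, asking whether a bi-Lipschitz copy of $c_0$ is what characterizes those $X$ for which $\free{X}$ is universal \cite[Question 1]{cdw}. A linear copy of $c_0$ is not necessary, by a recent example \cite{oa}.

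The usual way of showing that a free space is not universal is to show that it omits $c_0$. Using a theorem of Bourgain \cite{b}, it is proved in \cite{cdw} that $\free{\R^N}$ is weakly sequentially complete. Kochanek and Perneck\'a obtained the same conclusion for compact subsets of superreflexive spaces \cite{kp}, and Aliaga, No\^us, Petitjean and Proch\'azka removed the compactness assumption \cite[Corollary 2.5]{anpp}. Recently, Jung, Petitjean, Proch\'azka and Quilis extended the method to metric spaces of finite Nagata dimension \cite{jppq}. Between the superreflexive spaces and the spaces containing a bi-Lipschitz copy of $c_0$, these results leave a wide gap.

We close this gap for all Banach spaces and all their convex subsets. It turns out that the absence of $c_0$ is the only obstruction to universality. To state the criterion, let $\Delta=\{-1,1\}^\N$, let $\PP$ be its Haar probability, and let $r_n(\sigma)=\sigma_n$ be the Rademacher functions. Given a Borel probability $\lambda$ on a compact metric space $K$ and a bounded operator $S:L_1(\lambda\otimes\PP)\to X$, put
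\[
V_n(S)=\sup\sum_i\n{S(\ind{A_i}\otimes r_n)},
\]
where the supremum runs over the finite Borel partitions $(A_i)$ of $K$. Thus $V_n(S)$ is the variation of the vector measure $A\mapsto S(\ind{A}\otimes r_n)$. We say that $X$ has the \emph{fibred complete continuity property} (FCCP) if $V_n(S)\to0$ for all such $K$, $\lambda$ and $S$. If only one-point spaces $K$ were allowed, we would obtain the usual complete continuity property, by a theorem of Girardi and Johnson \cite[Corollary 4]{gj}.

\begin{thm}\label{t:main}
Let $M$ be a closed convex subset of a Banach space $X$, such that $0\in M$ and $\aspan(M)$ is dense in $X$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] $\free{M}$ is universal.
\item[(ii)] $\free{M}$ contains an isomorphic copy of $c_0$.
\item[(iii)] $X$ fails the FCCP.
\item[(iv)] There exist a cube $Q=\prod_n[0,a_n]\subseteq c_0$, where $0<a_n\to0$, a Lipschitz map $\pi:M\to Q$, and compactly supported probability measures $\Lambda(q)$ on $\pi^{-1}(q)$, $q\in Q$, such that $\Lambda:Q\to\free{M}$ is Lipschitz.
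\end{enumerate}
\end{thm}

Translating a set and taking its closure do not change its free space, so the theorem covers every non-empty convex set. Statement (iv) is the form in which the converse sought by Dutrieux and Ferenczi is true: $c_0$ has to be replaced by one of its cubes, and the points of $M$ by probability measures.

Theorem \ref{t:main} is proved in Section \ref{s:proof}, with the help of the lemmas in Section \ref{s:prep}. The construction behind (iv) rests on an idea that Perneck\'a and Smith used to establish the metric approximation property for free spaces over finite-dimensional convex sets \cite[Lemmas 3.2 and 3.3]{ps}. After convolution with a fixed kernel, all $1$-Lipschitz functions are differentiable with a common modulus. At a much finer scale, their increments are therefore governed by a single linear functional of norm at most one, whatever the norm and the dimension. We use this to show that a small random displacement of mean zero costs nothing to first order, and we repeat the step at infinitely many scales.

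In Section \ref{s:fccp} we compare the FCCP with classical properties and deduce the next result.

\begin{cor}\label{c:classes}
Let $X$ be a Banach space.
\begin{enumerate}
\item If $X$ has the Radon--Nikod\'ym property, then $\free{X}$ is not universal.
\item If $X$ is not strongly regular, then $\free{X}$ is universal.
\item If $X=Z^*$, then $\free{X}$ is universal if and only if $Z$ contains $\ell_1$.
\end{enumerate}
Moreover, there is a separable space with the point of continuity property whose free space is universal.
\end{cor}

The dual of the James tree space \cite{j} shows that the converse of (1) is false, and the last assertion does the same for (2). The criterion also differs from the one proposed in \cite{cdw}, since the dual of a space containing $\ell_1$ can have finite cotype.

Theorem \ref{t:main} yields an invariant of Lipschitz embeddings as well.

\begin{cor}\label{c:invariant}
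Let $M$ and $X$ be as in Theorem \ref{t:main}. If $M$ admits a bi-Lipschitz embedding into a Banach space with the FCCP, then $X$ has the FCCP.
\end{cor}

Our proof uses convexity in an essential way. We leave open the question of whether (i) and (ii) are equivalent for all metric spaces.

\section{The fibred complete continuity property}\label{s:fccp}

The FCCP is an isomorphic invariant and passes to closed subspaces. We first give two classes of spaces that have it.

\begin{prop}\label{p:positive}
Suppose that $X$ has the Radon--Nikod\'ym property, or that $X=Z^*$, where $Z$ does not contain $\ell_1$. Then $X$ has the FCCP.
\end{prop}

\begin{proof}
Let $S:L_1(\lambda\otimes\PP)\to X$ be bounded. In the first case, $S$ is given by integration against a bounded Bochner measurable function $v$, so
\[
V_n(S)\le\int_K\Big\|\int_\Delta r_n(\sigma)v(x,\sigma)\dd\PP(\sigma)\Big\|\dd\lambda(x).
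\]
The Rademacher coefficients of a Bochner integrable function tend to $0$. Hence $V_n(S)\to0$, by dominated convergence.

In the second case, the formula
\[
\int U(\ind{A}z)\,h\dd\PP=\ip{S(\ind{A}\otimes h)}{z},\qquad z\in Z,\ h\in L_1(\PP),
\]
defines an operator $U:L_2(\lambda;Z)\to L_\infty(\PP)$ with $\n{U}\le\n{S}$. Choose simple functions $G_n:K\to B_Z$ such that $\int r_nUG_n\dd\PP\ge\frac12V_n(S)$. By a theorem of Maurey and Pisier \cite{p}, $L_2(\lambda;Z)$ does not contain $\ell_1$. According to Rosenthal's theorem, every subsequence of $(G_n)$ has a weakly Cauchy subsequence. Along the latter, $\int r_nUG_n\dd\PP\to0$, because $(r_n)$ is weakly null and $L_1(\PP)$ has the Dunford--Pettis property. Thus $V_n(S)\to0$.
\end{proof}

A Banach space is \emph{strongly regular} if each of its non-empty bounded convex subsets admits convex combinations of non-empty relatively weakly open subsets having arbitrarily small diameter; see \cite{ggms}.

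From now on, we write $\Delta_n=\{-1,1\}^n$ and $\T=\bigcup_{n\ge0}\Delta_n$. For $s\in\T$, we denote its length by $|s|$, its initial segment of length $k$ by $s|k$, and the set of its extensions in $\Delta$ by $[s]$.

\begin{prop}\label{p:regular}
Every space with the FCCP is strongly regular.
\end{prop}

\begin{proof}
Suppose that $X$ is not strongly regular. Take $\alpha>0$ and a non-empty convex set $C\subseteq B_X$ for which all the convex combinations above have diameter greater than $4\alpha$. We construct finite probability spaces $\Omega_n$ and maps $u_n:I_n\to C$, where $I_n=\Omega_1\times\dots\times\Omega_n\times\Delta_n$ carries the product measure. Start with any $u_0\in C$.

Given $u_{n-1}$, consider the pairs $(u^+,u^-)$ of maps from $I_{n-1}$ to $C$ for which $\n{\E u^+-\E u^-}>4\alpha$. By the choice of $C$, the pair $(u_{n-1},u_{n-1})$ lies in the weak closure of this set of pairs. By Mazur's theorem, it is within uniform distance $2^{-n}\alpha$ of a convex combination $\sum_{j\in\Omega_n}p_j(u_j^+,u_j^-)$ of them. Give $\Omega_n$ the weights $p_j$. Let $u_n$ be equal to $u_j^\pm$ when the new coordinates are $\omega_n=j$ and $\sigma_n=\pm1$.

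Let $\lambda$ be the product measure on $K=\prod_n\Omega_n$. The average of $u_n$ over $(\omega_n,\sigma_n)$ is within $2^{-n}\alpha$ of $u_{n-1}$. So if $h\in L_1(\lambda\otimes\PP)$ depends only on the coordinates in $I_n$, then $Sh=\lim_m\E(hu_m)$ exists, and
\[
\n{Sh}\le\n{h}_1,\qquad\n{Sh-\E(hu_n)}\le\alpha\n{h}_1.
\]
Extend $S$ by continuity. Partitioning $K$ according to the value of $\omega_n$, we obtain
\[
V_n(S)\ge\sum_{j\in\Omega_n}p_j\big(\tfrac12\n{\E u_j^+-\E u_j^-}-\alpha\big)\ge\alpha.\qedhere
\]
\end{proof}

A space has the \emph{point of continuity property} (PCP) if the identity map of each non-empty closed bounded subset has a point of weak-to-norm continuity. This implies strong regularity. We shall use the following criterion of Bourgain and Rosenthal \cite{br}. Suppose that $X$ has a finite-dimensional decomposition, and that $\sum_jy_j$ converges whenever it has bounded partial sums and the $y_j$ are successive blocks, with at least one summand of the decomposition skipped between any two of them. Then $X$ has the PCP. The example below is modelled on the predual of the James tree space, and is built by the interpolation method of \cite{dfjp}.

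\begin{prop}\label{p:pcp}
There is a separable Banach space that has the PCP and fails the FCCP.
\end{prop}

\begin{proof}
For $\tau\in\T$, let $I_\tau$ be the set of all members of $\T\cup\Delta$ that begin with $\tau$. These sets and their complements generate a compact metrizable topology on $\T\cup\Delta$. Let $Y$ be the $\ell_\infty$-sum of the spaces $\ell_1(\Delta_{|\tau|})$, $\tau\in\T$, and let $P_n$ be the projection on $Y$ that erases the coordinates with $|\tau|>n$. For a signed measure $m$ on $(\T\cup\Delta)\times\Delta$, define $Jm\in Y$ by
\[
(Jm)_\tau=\big(m(I_\tau\times[s])\big)_{s\in\Delta_{|\tau|}}.
\]
The set $W=\{Jm:\n{m}\le1\}\subseteq B_Y$ is absolutely convex, and compact for coordinatewise convergence. It is invariant under $P_n$, as we see by pushing $m$ forward under the map that truncates the first variable to length at most $n$.

Every $y=Jm$ has the following two properties.
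\begin{enumerate}
\item[(a)] For each $\ep>0$, the set $\{\tau:\n{y_\tau}>\ep\}$ is covered by finitely many branches of $\T$.
\item[(b)] The numbers $\n{y_\tau}$ converge along each branch.
\end{enumerate}
Indeed, the antichains of the subtree $\{\tau:|m|(I_\tau\times\Delta)>\ep\}$ have at most $\n{m}/\ep$ elements, which gives (a). For $\sigma\in\Delta$, the measures $m(I_{\sigma|n}\times\cdot)$ converge in norm to $m(\{\sigma\}\times\cdot)$, so $\n{y_{\sigma|n}}$ tends to the norm of this measure. Both properties are preserved by limits in $Y$.

Let $\n{\cdot}_k$ be the gauge of $2^kW+2^{-k}B_Y$, put $\tn{y}=(\sum_{k\ge1}\n{y}_k^2)^{1/2}$, and consider the Banach space
\[
X=\{y\in Y:\tn{y}<\infty\text{ and }\n{y-P_ny}_Y\to0\}
\]
with the norm $\tn{\cdot}$. We have $\n{y}_Y\le3\tn{y}$, and $\tn{y}\le1$ on $W$. Since
\[
\n{y-P_ny}_k\le\min\{2\n{y}_k,2^k\n{y-P_ny}_Y\},
\]
the levels of $\T$ form a finite-dimensional decomposition of $X$.

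Let $y$ be the coordinatewise sum of a skipped block series with bounded partial sums. The sets $2^kW+2^{-k}B_Y$ are coordinatewise compact, so $\tn{y}<\infty$. Hence $y$ is a limit in $Y$ of multiples of elements of $W$, and so it satisfies (a) and (b). As $y$ vanishes on infinitely many levels, the limits in (b) are $0$, and thus the sets in (a) are finite. Therefore $y\in X$ and the series converges. It follows that $X$ has the PCP.

Finally, $Sh=J(h\cdot(\PP\otimes\PP))$ defines a contraction from $L_1(\PP\otimes\PP)$ into $X$. For $\tau\in\Delta_n$, the $\tau$-th coordinate of $S(\ind{[\tau]}\otimes r_n)$ has norm $2^{-n}$. Thus $V_n(S)\ge\frac13$ for all $n$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{c:classes} and \ref{c:invariant}]
If $Z$ contains $\ell_1$, then $Z^*$ contains $L_1(\PP)$, by a theorem of Pe\l czy\'nski and Hagler \cite{h}. Taking $K$ to be a point and $S$ to be the embedding, we see that $Z^*$ fails the FCCP. Corollary \ref{c:classes} now follows from Theorem \ref{t:main} and the three propositions above.

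If $M$ has a bi-Lipschitz embedding into a space $Y$ with the FCCP, then $\free{M}$ embeds into $\free{Y}$, which omits $c_0$ by Theorem \ref{t:main}. A second application of the theorem gives Corollary \ref{c:invariant}.
\end{proof}

\section{Preparatory lemmas}\label{s:prep}

There are three implications to prepare. Lemmas \ref{l:norming} and \ref{l:control} allow us to test a copy of $c_0$ in a free space against smooth functions and a single measure. Lemmas \ref{l:tree} and \ref{l:frame} turn the failure of the FCCP into a system of approximate martingales, and Lemma \ref{l:smoothing} is the smoothing estimate that will be applied to their differences. Lemma \ref{l:cube} deals with free spaces over cubes.

Let $\mathcal C$ be the algebra of functions on $X$ of the form $g(z_1(x),\dots,z_k(x))$, where $k\in\N$, $g\in C^\infty(\R^k)$ and $z_i\in X^*$. Fix a compact convex set $K\subseteq X$ containing $0$. For $f\in\mathcal C$, write $\n{f}_K=\sup_K|f|$ and $\n{Df}_K=\sup_{x\in K}\n{Df(x)}$. The Lipschitz constant of $f$ on $K$ is at most $\n{Df}_K$.

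\begin{lem}\label{l:norming}
If $\mu\in\free{K}$, then $\n{\mu}=\sup\{\ip{f}{\mu}:f\in\mathcal C,\ \n{Df}_K\le1\}$.
\end{lem}

\begin{proof}
By density, we may suppose that $\mu$ is supported by a finite set $A\ni0$. Choose a linear contraction $Z:X\to\ell_\infty^k$ that is isometric on $A$. By McShane's theorem, each $1$-Lipschitz function on $A$ is the restriction of $g\circ Z$ for some $1$-Lipschitz function $g$ on $\ell_\infty^k$. The mollifications of $g$ are smooth and $1$-Lipschitz, and they converge uniformly to $g$.
\end{proof}

Every $\mu\in\free{K}$ with $\n{\mu}<1$ can be written as
\[
\mu=\sum_ic_i\frac{\delta(x_i)-\delta(y_i)}{\n{x_i-y_i}},\qquad c_i\ge0,\quad\sum_ic_i<1.
\]
Fix one such representation for each $\mu$. Let $\ell_i$ be the uniform probability on the segment $[y_i,x_i]$, and put
\[
\nu_\mu=\sum_ic_i\ell_i,\qquad m_\mu=\sum_ic_i\frac{x_i-y_i}{\n{x_i-y_i}}\,\ell_i.
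\]
Then $m_\mu$ is an $X$-valued measure on $K$, and
\begin{equation}\label{e:rep}
|m_\mu|\le\nu_\mu,\qquad\nu_\mu(K)<1,\qquad\ip{f}{\mu}=\int Df\dd m_\mu\quad(f\in\mathcal C).
\end{equation}

The products of cut-off functions in the next proof go back to Bourgain \cite{b}; see also \cite{kp,jppq}. As in \cite[Lemma 2.7]{ps}, each cut-off is fixed before the function that it multiplies, and that function is taken to be so small that the derivative of the cut-off does no harm. A set is \emph{weakly precompact} if every sequence in it has a weakly Cauchy subsequence.

\begin{lem}\label{l:control}
Let $W$ be a weakly precompact subset of the open unit ball of $\free{K}$, and let $0<\ep<1$. There exist a probability $\lambda$ on $K$ and $C>0$ such that
\[
|\ip{f}{\mu}|\le\ep\n{Df}_K+C\Big(\n{f}_K+\int\n{Df}\dd\lambda\Big)\qquad(f\in\mathcal C,\ \mu\in W).
\]
\end{lem}

\begin{proof}
For a finite positive measure $\lambda$ on $K$ and $\eta>0$, let $W(\lambda,\eta)$ be the set of $\mu\in W$ for which some $f\in\mathcal C$ satisfies
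\begin{equation}\label{e:witness}
\n{Df}_K\le1,\qquad\n{f}_K+\int\n{Df}\dd\lambda\le\eta,\qquad|\ip{f}{\mu}|>\ep.
\end{equation}
Suppose that the lemma is false. Normalizing the functions that violate it for large $C$, we see that none of these sets is empty. They form a filter base, since measures can be added. Let $\mathcal U$ be an ultrafilter on $W$ that contains them, and from now on let $\lambda$ be the weak$^*$ limit of $\nu_\mu$ along $\mathcal U$. Note that $\lambda(K)\le1$.

We construct $\psi_n\in\mathcal C$ such that $0\le\psi_n\le1$ on $K$ and $\int(1-\psi_n)\dd\lambda<\ep/4$, starting with $\psi_1=1$. Given $\psi_n$, take $\eta_n>0$ with
\[
\eta_n(1+\n{D\psi_n}_K)\le2^{-n-1}\ep\quad\text{and}\quad\int(1-\psi_n)\dd\lambda+2\eta_n<\ep/4.
\]
By the choice of $\mathcal U$ and $\lambda$, there is $\mu_n\in W(\lambda,\eta_n)$ such that $\int(1-\psi_n)\dd\nu_{\mu_n}<\ep/4$. Let $f_n$ be a corresponding function as in \eqref{e:witness}. By the Stone--Weierstrass theorem, there is $\psi_{n+1}\in\mathcal C$ which, on $K$, takes values in $[0,1]$ and is within $\eta_n$ of $\psi_n(1-\n{Df_n})$. Then $\int(1-\psi_{n+1})\dd\lambda<\ep/4$, so the construction continues.

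Put $g_n=\psi_nf_n$. On $K$ we have
\[
\n{Dg_n}\le\psi_n\n{Df_n}+\eta_n\n{D\psi_n}_K\le\psi_n-\psi_{n+1}+2^{-n},
\]
so $\sum_n\n{Dg_n}\le2$. By \eqref{e:rep}, the map $\mu\mapsto(\ip{g_n}{\mu})_n$ is a bounded operator from $\free{K}$ into $\ell_1$. By Schur's theorem, the image of $W$ is relatively compact, whence $\ip{g_n}{\mu_n}\to0$. However,
\[
|\ip{f_n-g_n}{\mu_n}|\le\int(1-\psi_n)\dd\nu_{\mu_n}+\eta_n\n{D\psi_n}_K\le\ep/2,
\]
so $|\ip{g_n}{\mu_n}|\ge\ep/2$ for all $n$. This is a contradiction.
\end{proof}

The next lemma is a variant of the factorization theorem of Girardi and Johnson \cite{gj}. We include a proof, because it matters to us that the functionals come from a countable set.

\begin{lem}\label{l:tree}
Let $(\zeta_n)$ be a sequence in the unit ball of $L_\infty(\PP)$ such that $\int\zeta_nr_n\dd\PP\not\to0$. Then there exist indices $i_k,j_k$, $k\in\N$, and a bounded family $(h_s)_{s\in\T}$ in $L_1(\PP)$, such that
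\begin{equation}\label{e:tree}
h_\varnothing=0,\qquad h_s=\tfrac12(h_{(s,1)}+h_{(s,-1)}),\qquad\int(\zeta_{i_k}-\zeta_{j_k})h_s\dd\PP=s_k\quad(k\le|s|).
\end{equation}
\end{lem}

\begin{proof}
As $(r_n)$ is weakly null in $L_2(\PP)$, the set of all $\zeta_n$ is not relatively compact there. Take differences along a separated, weakly convergent subsequence. This gives a weak$^*$ null sequence $(\phi_n)$ in $L_\infty(\PP)$, consisting of functions of the form $\zeta_i-\zeta_j$, with $\inf_n\n{\phi_n}_2>0$. We may assume that $\phi_n^2$ converges weak$^*$ to some $g\neq0$. Choose $c>0$ so that $B=\{g\ge4c\}$ has positive measure, and let $\theta$ be equal to $c/g$ on $B$ and to $0$ elsewhere. Then $|\theta\phi_n|\le\frac12$.

If $p$ is a probability density supported by $B$, then so are the functions
\[
p_n^\pm=p\Big(1\pm\Big(\theta\phi_n-\int p\theta\phi_n\dd\PP\Big)\Big).
\]
Their average is $p$. As $n\to\infty$, we have $p_n^\pm\to p$ weakly and $\int\phi_np_n^\pm\dd\PP\to\pm c$. Start with $p_\varnothing=\ind{B}/\PP(B)$, and put $p_{(s,\pm1)}=(p_s)_{n_k}^\pm$ for $s\in\Delta_{k-1}$. By choosing each $n_k$ large enough in turn, we ensure that
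\[
\Big|c^{-1}\int\phi_{n_k}p_s\dd\PP-s_k\Big|<4^{-k}\qquad(k\le|s|).
\]

It remains to remove the errors. Let $U$ be the contraction on $L_1(\PP)$ given by $U(2^{|s|}\ind{[s]})=p_s$. The functions $\chi_k=c^{-1}U^*\phi_{n_k}$ satisfy $\n{\chi_k-r_k}_\infty\le4^{-k}$. Hence the operator
\[
Nh=h+\sum_k\Big(\int(\chi_k-r_k)h\dd\PP\Big)r_k
\]
is invertible on $L_1(\PP)$, and $N^*r_k=\chi_k$. The functions $h_s=c^{-1}UN^{-1}(2^{|s|}\ind{[s]}-1)$ now satisfy \eqref{e:tree}, where $\zeta_{i_k}-\zeta_{j_k}=\phi_{n_k}$.
\end{proof}

\begin{lem}\label{l:frame}
Suppose that $X$ fails the FCCP, and let $X_0$ be a dense linear subspace of $X$. Then there exist $R>0$, a probability space $\Omega$, and a refining sequence $\B_0=\{\Omega\},\B_1,\B_2,\dots$ of finite partitions of $\Omega$ into sets of positive measure, with the following property. For $n\ge1$ and $e\in\Delta_n$, there are maps $z_n:\Omega\to B_{X^*}$ and $v_e:\Omega\to X_0$, constant on the members of $\B_n$, such that everywhere on $\Omega$
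\begin{equation}\label{e:frame}
\n{v_e}\le R,\qquad z_k(v_e)=e_k\quad(k\le n),\qquad\n{\E(v_e\mid\B_{n-1})-v_{e|(n-1)}}\le2^{-n},
\end{equation}
where $v_\varnothing=0$.
\end{lem}

\begin{proof}
Let $K$, $\lambda$ and $S$ witness the failure of the FCCP, with $\n{S}\le1$. For each $n$, choose a simple Borel function $G_n=\sum_i\ind{A_i}x_i^*$ from $K$ into $B_{X^*}$, such that
\[
\sum_ix_i^*(S(\ind{A_i}\otimes r_n))\ge\tfrac12V_n(S).
\]
Let $\zeta_n$ be a Borel version of $\sum_i\ind{A_i\times\Delta}S^*x_i^*$, bounded by $1$. Then $\iint\zeta_nr_n\dd\PP\dd\lambda\not\to0$. By dominated convergence, the sequence $(\zeta_n(x,\cdot))_n$ satisfies the hypothesis of Lemma \ref{l:tree} for all $x$ in a set of positive measure.

The set of all
\[
(x,(i_k,j_k)_k,(h_s)_s)\in K\times(\N^2)^\N\times L_1(\PP)^\T
\]
for which $(h_s)$ is bounded and \eqref{e:tree} holds for $(\zeta_n(x,\cdot))_n$ is Borel. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{k}, a Borel subset of a product of Polish spaces has a universally measurable selection over its projection. So there are a Borel set $K_0\subseteq K$ of positive measure and $R_0>0$, such that $i_k$, $j_k$ and $h_s$ can be chosen as Borel functions of $x\in K_0$, with $\n{h_s(x)}_1\le R_0$ for all $x$ and $s$. We regard each $h_s$ as an element of $L_1(\lambda\otimes\PP)$ that vanishes off $K_0\times\Delta$.

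Let $\mathcal P_n$ be the countable partition of $K_0$ determined by the values of
\[
i_k(x),\quad j_k(x),\quad G_{i_k(x)}(x),\quad G_{j_k(x)}(x)\qquad(k\le n),
\]
with its null members discarded. The pairs $(A,s)\in\mathcal P_n\times\Delta_n$, with weights $2^{-n}\lambda(A)/\lambda(K_0)$, form the $n$-th level of a countably branching probability tree. At the node $(A,s)$, define
\[
z_n=\tfrac12s_n\big(G_{i_n(x)}(x)-G_{j_n(x)}(x)\big)\quad(x\in A),\qquad v_e=\frac{2}{\lambda(A)}S(\ind{A\times\Delta}h_{se}),
\]
where $se$ is the coordinatewise product. Then $\n{v_e}\le2R_0$. By \eqref{e:tree} and the definition of $\zeta_n$, along each branch we have $z_k(v_e)=s_k(se)_k=e_k$ for $k\le n$. Averaging first over $s_n$ and then over $A$, we see that the conditional mean of $v_e$ over the successors of a node of level $n-1$ is the value of $v_{e|(n-1)}$ at that node.

We now make two small changes. First, working upwards from the root, retain only finitely many successors of each retained node, and renormalize their conditional probabilities. As the $v_e$ are bounded, we can retain enough of them to change the conditional means at level $n$ by at most $2^{-n-1}$. Second, at each node of level $n\ge1$, move each $v_e$ by at most $2^{-n-3}$ to a point of $X_0$, without changing its images under $z_1,\dots,z_n$. This is possible because a dense subspace meets each closed affine subspace of finite codimension in a dense set. Let $\Omega$ be the set of branches of the new tree, and let $\B_n$ be the partition given by its $n$-th level. Then \eqref{e:frame} holds with $R=2R_0+1$.
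\end{proof}

The following estimate is our version of \cite[Lemma 3.2]{ps}. The functions $g_i$ in it are allowed to be discontinuous.

\begin{lem}\label{l:smoothing}
Let $\rho$ be a smooth, compactly supported probability density on a finite-dimensional normed space $F\neq\{0\}$. There exists $L>0$ with the following property. Suppose that $f:F\to\R$ is $1$-Lipschitz, that $g_1,\dots,g_k$ are Borel functions with $|g_i-f|\le r$, that $d_1,\dots,d_k\in F$ have norm at most $t$, and that $p_1,\dots,p_k\ge0$ have sum $1$. Then
\[
\Big|\sum_ip_i\int_F\big(g_i(y+d_i)-g_i(y)\big)\rho(y)\dd y\Big|\le\Big\|\sum_ip_id_i\Big\|+Lt(r+t).
\]
\end{lem}

\begin{proof}
Put $L=\int\n{D\rho}$, and write $\tilde g(d)=\int g(y+d)\rho(y)\dd y$. If $g$ is bounded, then
\begin{equation}\label{e:tv}
|\tilde g(d)-\tilde g(0)|\le\n{g}_\infty\int|\rho(y-d)-\rho(y)|\dd y\le L\n{d}\n{g}_\infty.
\end{equation}
Thus replacing every $g_i$ by $f$ changes the sum by at most $Ltr$.

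The function $\tilde f$ is smooth and $1$-Lipschitz. Applying \eqref{e:tv} to the functions $f(\cdot+h)-f$ and letting $h\to0$, we get $\n{D\tilde f(d)-D\tilde f(0)}\le L\n{d}$. Consequently,
\[
|\tilde f(d_i)-\tilde f(0)-D\tilde f(0)d_i|\le Lt^2.
\]
To finish, average over $i$ and use the fact that $D\tilde f(0)$ is linear and has norm at most $1$.
\end{proof}

The cubes that we construct will be very thin. The last lemma shows that this does not matter.

\begin{lem}\label{l:cube}
If $0<a_n\to0$ and $Q=\prod_n[0,a_n]\subseteq c_0$, then $\free{Q}$ is universal.
\end{lem}

\begin{proof}
Let $E$ be a Banach space generated by unit vectors $x_1,x_2,\dots$, and let $E_k$ be the span of the first $k$ of them. Choose $x_j^*\in B_{E^*}$ and integers $N_1<N_2<\dots$ such that $\max_{j\le N_k}|x_j^*(x)|\ge\frac12\n{x}$ for $x\in E_k$. Put $b_j=\min_{i\le2j}a_i$, and define a $1$-Lipschitz map $J:E\to Q$ by
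\[
J(x)_{2j-1}=\dist(x_j^*(x),2b_j\Z),\qquad J(x)_{2j}=\dist(x_j^*(x)-\tfrac12b_j,2b_j\Z).
\]
On any interval of length at most $\frac12b_j$, one of the two sawtooth functions used here is affine, with slope $\pm1$. Hence
\begin{equation}\label{e:saw}
\n{J(x)-J(y)}\ge|x_j^*(x-y)|\quad\text{whenever}\quad\n{x-y}\le\tfrac12b_j.
\end{equation}

Choose $c_i>0$ so that $s_k:=\sum_{i\ge k}c_i\le b_{N_k}/12$ for all $k$, and consider the compact convex set $C=\{\sum_it_ix_i:0\le t_i\le c_i\}$. Let $x,y\in C$ be distinct, put $d=x-y$, and take $k$ with $6s_{k+1}<\n{d}\le6s_k$. Then $\dist(d,E_k)\le s_{k+1}<\frac16\n{d}$, so there is $j\le N_k$ with
\[
|x_j^*(d)|\ge\big(\tfrac12\cdot\tfrac56-\tfrac16\big)\n{d}=\tfrac14\n{d}.
\]
As $\n{d}\le\frac12b_{N_k}\le\frac12b_j$, it follows from \eqref{e:saw} that $J$ is bi-Lipschitz on $C$. Therefore $\free{Q}$ contains a copy of $\free{C}$, which contains a copy of $E$ by the theorem of Godefroy and Ozawa quoted in Section \ref{s:intro}.
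\end{proof}

\section{The proof of Theorem \ref{t:main}}\label{s:proof}

It is clear that (i) implies (ii). To pass from (ii) to (iii), we represent the signed sums of a $c_0$-basis by vector measures and assemble these into one operator. To pass from (iii) to (iv), we build a random point of $M$ by alternately smoothing and rounding, at ever finer scales. The use of a random series to produce elements of a free space comes from the proof of \cite[Theorem 3.1]{gk}.

\begin{proof}[Proof that \emph{(ii)} implies \emph{(iii)}]
If $M$ is a complete metric space, then any subspace of $\free{M}$ that does not contain $\ell_1$ embeds into $\free{K}$ for some compact $K\subseteq M$ \cite[Theorem 2.11]{anpp}. So there is an isomorphic embedding $T:c_0\to\free{K}$ with $\n{T}<1$, where we may take $K$ to be compact and convex, with $0\in K$. Let $(\mu_n)$ be the image of the unit vector basis.

By Lemma \ref{l:norming}, there are $\alpha\in(0,1)$ and $g_n\in\mathcal C$ such that $g_n(0)=0$, $\n{Dg_n}_K\le1$ and $\ip{g_n}{\mu_n}\ge9\alpha$. Since $(\mu_n)$ is weakly null, we may pass to a subsequence and assume that $(g_n)$ converges uniformly on $K$ and $|\ip{g_{n-1}}{\mu_n}|\le\alpha$, where $g_0=0$. The functions $f_n=\frac12(g_n-g_{n-1})$ satisfy
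\begin{equation}\label{e:fn}
\n{Df_n}_K\le1,\qquad\n{f_n}_K\to0,\qquad\ip{f_n}{\mu_n}\ge4\alpha.
\end{equation}
Apply Lemma \ref{l:control} to $W=T(B_{c_0})$ and $\ep=\alpha$, obtaining $\lambda$ and $C$. Put $\kappa=\lambda\otimes\PP$.

For $N\in\N$ and $\sigma\in\Delta$, let $\gamma(N,\sigma)=\sum_{n\le N}\sigma_n\mu_n\in W$. Define measures $\nu_N$ and $m_N$ on $K\times\Delta$ by
\[
\mathrm{d}\nu_N(x,\sigma)=\mathrm{d}\nu_{\gamma(N,\sigma)}(x)\dd\PP(\sigma),\qquad\mathrm{d}m_N(x,\sigma)=\mathrm{d}m_{\gamma(N,\sigma)}(x)\dd\PP(\sigma).
\]
Let $\mathcal A$ be the algebra spanned by the functions $f(x)w(\sigma)$, where $f\in\mathcal C$ and $w$ is a Walsh function. It is uniformly dense in $C(K\times\Delta)$. For $F\in\mathcal A$, we write $DF$ for the derivative in $x$. By \eqref{e:rep},
\begin{equation}\label{e:stokes}
\int DF\dd m_N=\int\ip{F(\cdot,\sigma)}{\gamma(N,\sigma)}\dd\PP(\sigma).
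\end{equation}

We claim that $\{\int F\dd m_N:N\in\N\}$ is relatively norm compact for each $F\in\mathcal A$. It suffices to consider $F=fw$. Let $B_f:\free{K}\to X$ be the linearization of $x\mapsto f(x)x$, and let $\theta_N$ be the scalar measure given by $\mathrm{d}\theta_N=w\,Df\dd m_N$. Applying \eqref{e:stokes} to $z(x)f(x)w(\sigma)$ for every $z\in X^*$, we find that
\[
\int fw\dd m_N=B_f\Big(\int w(\sigma)\gamma(N,\sigma)\dd\PP(\sigma)\Big)-\int x\dd\theta_N(x,\sigma).
\]
The argument of $B_f$ is $\mu_n$ if $w=r_n$ and $n\le N$, and is $0$ otherwise. The last integral lies in the compact set $\n{Df}_K\conv(K\cup-K)$. This proves the claim.

Take limits along a free ultrafilter on $\N$. The measures $\nu_N$ converge weak$^*$ to a measure $\nu$, and $S_0F=\lim_N\int F\dd m_N$ exists in norm for $F\in\mathcal A$. Since $\n{S_0F}\le\int|F|\dd\nu$, the map $S_0$ extends to a contraction from $L_1(\nu)$ into $X$. Let $m(A)=S_0\ind{A}$, so that $|m|\le\nu$. For $F\in\mathcal A$, the derivative $DF$ is a finite sum of fixed functionals with coefficients in $\mathcal A$, so $\int DF\dd m=\lim_N\int DF\dd m_N$. From \eqref{e:stokes} and Lemma \ref{l:control}, we obtain
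\begin{gather}
\int r_nDf_n\dd m=\ip{f_n}{\mu_n}\ge4\alpha,\label{e:lower}\\
\Big|\int DF\dd m\Big|\le\alpha\sup_{K\times\Delta}\n{DF}+C\Big(\sup_{K\times\Delta}|F|+\int\n{DF}\dd\kappa\Big)\qquad(F\in\mathcal A).\label{e:upper}
\end{gather}

It remains to replace $\nu$ by the product measure $\kappa$. By the Lebesgue decomposition and Markov's inequality, there is a Borel set $B\subseteq K\times\Delta$ on which $\nu$ is dominated by a multiple of $\kappa$, and whose complement $B'$ satisfies $\kappa(B')<\alpha/C$. Approximating $\ind{B'}$ in $L_1(\nu+\kappa)$, choose $\psi\in\mathcal A$ such that $0\le\psi\le1$ on $K\times\Delta$ and
\[
\int|\psi-\ind{B'}|\dd\nu<\alpha,\qquad\int\psi\dd\kappa<\alpha/C.
\]
Put $F_n=\psi r_nf_n$. By \eqref{e:fn}, both $F_n$ and $DF_n-\psi r_nDf_n$ tend to $0$ uniformly on $K\times\Delta$. Hence \eqref{e:upper} gives
\[
\limsup_n\Big|\int_{B'}r_nDf_n\dd m\Big|\le\alpha+\limsup_n\Big|\int DF_n\dd m\Big|\le3\alpha.
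\]
The formula $Sh=S_0(\ind{B}h)$ defines a bounded operator from $L_1(\kappa)$ into $X$. The number $\int_Br_nDf_n\dd m$ is the integral of $Df_n:K\to B_{X^*}$ against the vector measure $A\mapsto S(\ind{A}\otimes r_n)$, so it is at most $V_n(S)$. In view of \eqref{e:lower}, $\liminf_nV_n(S)\ge\alpha$.
\end{proof}

\begin{proof}[Proof that \emph{(iii)} implies \emph{(iv)}]
An operator witnessing the failure of the FCCP has separable range. So there is a sequence $(x_i)_{i\ge1}$ in $M\cap B_X$, with linear span $X_0$, such that $\overline{X_0}$ fails the FCCP. In particular, $X_0$ is infinite-dimensional. Put
\[
x_0=\sum_{i\ge1}2^{-i-1}x_i,\qquad H=\Big\{\sum_{i\ge1}t_ix_i:|t_i|\le2^{-i-1}\Big\}.
\]
Then $H$ is compact and absolutely convex, and $x_0+H\subseteq M$. Moreover, $H$ contains a neighbourhood of $0$ in each finite-dimensional subspace of $X_0$. Apply Lemma \ref{l:frame} in $\overline{X_0}$, and extend the functionals to $X$ by the Hahn--Banach theorem.

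\emph{Step 1: the directions.} For $e\in\Delta_n$, let $d_e=v_e-v_{e|(n-1)}$. By \eqref{e:frame},
\begin{equation}\label{e:diff}
\n{d_e}\le2R,\qquad z_k(d_e)=0\quad(k<n),\qquad\n{\E(d_e\mid\B_{n-1})}\le2^{-n}.
\end{equation}
Fix any $s\in\Delta_{n-1}$ and put $u_n=\frac12(d_{(s,1)}-d_{(s,-1)})$. Then $z_n(u_n)=1$, and $z_k(u_n)=0$ for $k<n$. For $\omega\in A\in\B_{n-1}$, let $F_n(\omega)$ be the span of the values taken on $A$ by the maps $d_e$, $e\in\Delta_n$. This is a non-zero finite-dimensional subspace of $X_0$, and it is annihilated by $z_k(\omega)$ for $k<n$.

We also need vectors that record the member of $\B_n$ containing $\omega$. Let $N_n$ be the span of all values of the maps $v_e$, $|e|\le n$, and of the previously defined maps $w_k$, $k<n$. It is finite-dimensional. Choose $w\in X_0$ that is annihilated by all values of $z_1,\dots,z_n$ and satisfies $\dist(w,N_n)=1$. Enumerate $\B_n$, and let $w_n$ be equal to $jw$ on its $j$-th member.

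\emph{Step 2: the scales.} For $n=1,2,\dots$ in turn, we make the following choices. First we choose smooth, compactly supported probability densities $\rho_n(\omega)$ on $F_n(\omega)$, depending only on the member of $\B_{n-1}$ that contains $\omega$. Let $L_n$ be the largest of their finitely many constants from Lemma \ref{l:smoothing}. Then we choose $b_n>0$, and finally $0<a_n\le\min\{b_n/3,2^{-n}\}$. Put
\[
\gamma_n=\sup\n{b_nw_n(\omega)+tu_n(\omega)},\qquad\beta_n=\gamma_n+\sup\n{y},
\]
where the suprema run over $\omega\in\Omega$, $t\in[0,2a_n]$ and $y\in\supp\rho_n(\omega)$. By making the supports, $b_n$ and $a_n$ small enough, we can arrange that
\begin{equation}\label{e:inside}
y+b_nw_n(\omega)+tu_n(\omega)\in2^{-n}H
\end{equation}
for all such $\omega$, $t$ and $y$, and that
\[
\gamma_n\le2^{-n-1}/L_n,\qquad\beta_{n+1}\le\tfrac12\min\{\beta_n,\ b_n/3,\ 2^{-n-1}/L_n\}.
\]
It follows that
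\begin{equation}\label{e:scales}
\gamma_n+\sum_{k>n}\beta_k\le2^{-n}/L_n,\qquad\sum_{k>n}\beta_k\le b_n/3.
\end{equation}
Let $Q=\prod_n[0,a_n]$.

\emph{Step 3: the measures.} Given $q\in\R^\N$, $\omega\in\Omega$ and a sequence $y=(y_n)$ in $X$, define $\xi_n=\xi_n(q,\omega,y)$ by $\xi_0=0$ and
\[
\xi_n=\xi_{n-1}+y_n+b_nw_n(\omega)+t_nu_n(\omega),
\]
where $t_n$ is the unique number in $[0,2a_n)$ for which
\begin{equation}\label{e:round}
z_n(\omega)(\xi_n)\equiv q_n\pmod{2a_n}.
\end{equation}
Call $(\omega,y)$ \emph{admissible} if $y_n\in\supp\rho_n(\omega)$ for all $n$. By \eqref{e:inside}, $\xi_n(q,\omega,y)$ then converges to a point $\xi(q,\omega,y)\in H$, uniformly in $q$ and in the admissible pair.

Choose $\omega\in\Omega$ at random. Conditionally on $\omega$, let $\eta=(\eta_n)$ be a sequence of independent random vectors, where $\eta_n$ has density $\rho_n(\omega)$. For $q\in Q$, define $\Lambda(q)$ to be the law of $x_0+\xi(q,\omega,\eta)$. It is supported by the compact set $x_0+H\subseteq M$.

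\emph{Step 4: the map $\pi$.} Let $q,q'\in Q$, and let $\xi=\xi(q,\omega,y)$ and $\xi'=\xi(q',\omega',y')$, where both pairs are admissible. We claim that
\begin{equation}\label{e:read}
|q_n-q_n'|\le\n{\xi-\xi'}\qquad(n\in\N).
\end{equation}
Suppose first that $\omega$ and $\omega'$ lie in the same member of $\B_n$. The functional $z=z_n(\omega)=z_n(\omega')$ annihilates $\xi-\xi_n$ and $\xi'-\xi_n'$, by Step 1. Hence $z(\xi-\xi')\equiv q_n-q_n'$ modulo $2a_n$. As $|q_n-q_n'|\le a_n$, we get $|q_n-q_n'|\le|z(\xi-\xi')|\le\n{\xi-\xi'}$.

Now suppose that they lie in different members. Both $\xi_n-b_nw_n(\omega)$ and $\xi_n'-b_nw_n(\omega')$ belong to $N_n$, so $\n{\xi_n-\xi_n'}\ge b_n$. By \eqref{e:scales}, $\n{\xi-\xi'}\ge b_n/3\ge a_n$. This proves \eqref{e:read}.

Thus $x_0+\xi(q,\omega,y)\mapsto q$ is a well-defined $1$-Lipschitz map from a subset of $M$ into $Q$. Extend its $n$-th coordinate by McShane's theorem, and truncate the extension to $[0,a_n]$. We obtain a $1$-Lipschitz map $\pi:M\to Q$ such that $\Lambda(q)$ is carried by $\pi^{-1}(q)$.

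\emph{Step 5: $\Lambda$ is Lipschitz.} Fix a $1$-Lipschitz function $f:X\to\R$ and $m\in\N$. The vector $\xi_m$ depends only on the first $m$ coordinates of $q$ and $y$, so we can define
\[
\Phi(q)=\E f(\xi_m(q,\omega,\eta)),\qquad q\in\R^m.
\]
Let $q\in\R^m$, $e\in\Delta_m$ and $t>0$. For $0\le n\le m$, let $\eta^{(n)}$ be obtained from $\eta$ by adding $td_{e|k}(\omega)$ to $\eta_k$ for each $k\le n$, and put
\[
E_n=\E f(\xi_m(q+te,\omega,\eta^{(n)})).
\]
In particular, $E_0=\Phi(q+te)$.

We first compare $E_m$ with $\Phi(q)$. By induction on $n\le m$,
\begin{equation}\label{e:shift}
\xi_n(q+te,\omega,\eta^{(m)})=\xi_n(q,\omega,\eta)+tv_{e|n}(\omega).
\end{equation}
Indeed, if this holds for $n-1$, then the change of arguments adds $tv_{e|(n-1)}+td_{e|n}=tv_{e|n}$ to $\xi_{n-1}+y_n$. Since $z_n(tv_{e|n})=te_n$, the same number $t_n$ solves \eqref{e:round} on both sides. From \eqref{e:shift} we get
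\begin{equation}\label{e:end}
|E_m-\Phi(q)|\le Rt.
\end{equation}

Next we compare $E_n$ with $E_{n-1}$. Condition on the member $A$ of $\B_{n-1}$ that contains $\omega$, and on $\eta_1,\dots,\eta_{n-1}$. This fixes the space $F=F_n(\omega)$, the density $\rho=\rho_n(\omega)$, and the value $x$ of $\xi_{n-1}$, which is the same in both expectations. Let $A_1,\dots,A_k$ be the members of $\B_n$ contained in $A$, let $p_i$ be their conditional probabilities, and let $d_i$ be the value of $td_{e|n}$ on $A_i$.

For $y\in F$, run the recursion from $\xi_{n-1}=x$, with parameter $q+te$, with $y_n=y$, and with $y_j=\eta_j$ for $j>n$. Let $g_i(y)$ be the mean of the resulting value of $f(\xi_m)$, given that $\omega\in A_i$. This is a Borel function of $y$. By \eqref{e:scales},
\[
|g_i(y)-f(x+y)|\le2^{-n}/L_n\qquad(y\in F).
\]
Under our conditioning, $\eta_n$ has density $\rho$ and is independent of $(\omega,\eta_{n+1},\eta_{n+2},\dots)$. So the conditional difference between the two expectations is
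\[
\sum_ip_i\int_F\big(g_i(y+d_i)-g_i(y)\big)\rho(y)\dd y.
\]
By \eqref{e:diff}, $\n{d_i}\le2Rt$ and $\n{\sum_ip_id_i}\le2^{-n}t$. Lemma \ref{l:smoothing} therefore yields
\[
|E_n-E_{n-1}|\le(1+2R)2^{-n}t+4R^2L_nt^2.
\]
Summing over $n$ and using \eqref{e:end}, we arrive at
\[
|\Phi(q+te)-\Phi(q)|\le(1+3R)t+4R^2t^2\sum_{n\le m}L_n.
\]

This holds for all $q$ and $t$, so the quadratic term disappears when the segment $[q,q+te]$ is divided into many equal parts. Every $h\in\R^m$ is a sum $\sum_{e\in\Delta_m}t_ee$, with $t_e\ge0$ and $\sum_et_e=\n{h}_\infty$. Hence $\Phi$ is $(1+3R)$-Lipschitz with respect to the supremum norm. Let $m\to\infty$ and take the supremum over $f$. We conclude that
\[
\n{\Lambda(q)-\Lambda(q')}\le(1+3R)\n{q-q'}_\infty\qquad(q,q'\in Q).\qedhere
\]
\end{proof}

\begin{proof}[Proof that \emph{(iv)} implies \emph{(i)}]
Let $T:\free{Q}\to\free{M}$ be the linearization of $q\mapsto\Lambda(q)-\Lambda(0)$. Since $\Lambda(q)$ is a probability measure on $\pi^{-1}(q)$, we have $\ip{g\circ\pi}{T\mu}=\ip{g}{\mu}$ for all $g\in\Lip_0(Q)$ and $\mu\in\free{Q}$. Hence $\n{\mu}\le\Lip(\pi)\n{T\mu}$, and $T$ is an isomorphic embedding. By Lemma \ref{l:cube}, $\free{M}$ is universal.
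\end{proof}

\end{document}
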